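\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\diag}{diag}

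\begin{document}
\title{The blow-up rate of the Hermitian-Yang-Mills flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the Hermitian-Yang-Mills flow near its singular set, for an arbitrary holomorphic vector bundle over a compact K\"ahler manifold. Up to subexponential factors, the evolved metric and its curvature radius are given on the whole of space-time by subanalytic functions built from the Harder-Narasimhan filtration. It follows that the curvature has an exact exponential growth rate. This rate is a rational linear combination of the normalized slopes, and it is positive precisely when the filtration is not a filtration by subbundles. We obtain a similar description of Hermitian-Einstein metrics near arbitrary singularities of a reflexive sheaf.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega)$ be a compact K\"ahler manifold of dimension $n$, and let $E$ be a holomorphic vector bundle of rank $r$ over $M$. The slope of a torsion-free sheaf $\cF$ is
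\[
\mu(\cF)=\frac{1}{\rank \cF}\int_M c_1(\cF)\wedge\frac{\omega^{n-1}}{(n-1)!},
\]
and the words stable, semistable and polystable always refer to slopes. The Harder-Narasimhan filtration
\begin{equation}\label{HN}
0=\cE_0\subset\cE_1\subset\cdots\subset\cE_k=E
\end{equation}
is the unique filtration whose quotients $\cQ_j=\cE_j/\cE_{j-1}$ are torsion-free and semistable, with strictly decreasing slopes. Filtering each $\cQ_j$ further, with stable torsion-free quotients of the same slope, gives a Harder-Narasimhan-Seshadri filtration. We write $\Sigma_{alg}$ for the set where its quotients are not all locally free. Put
\[
\lambda=\frac{2\pi\mu(E)}{\Vol(M)},\qquad \lambda_j=\frac{2\pi\mu(\cQ_j)}{\Vol(M)}-\lambda .
\]

Donaldson \cite{Do} proved that the Hermitian-Yang-Mills flow
\begin{equation}\label{flow}
H^{-1}\frac{\partial H}{\partial t}=-2(\sqrt{-1}\Lambda_\omega F_H-\lambda),\qquad H(0)=H_0,
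\end{equation}
has a solution for all $t\ge 0$, along which $|\Lambda_\omega F_H|$ stays bounded. Up to gauge it is the Yang-Mills flow of Atiyah and Bott \cite{AB}. Bando and Siu \cite{BS} conjectured that the limit is the double dual of the graded sheaf of the Harder-Narasimhan-Seshadri filtration. This was proved by Daskalopoulos and Wentworth \cite{DW1} for surfaces, and by Jacob \cite{Ja} and Sibley \cite{Sib} in general. By \cite{DW2,SW}, the curvature blows up exactly along $\Sigma_{alg}$.

Direct estimates away from $\Sigma_{alg}$ were studied by Collins and Jacob \cite{CJ} and by Li, Zhang and Zhang \cite{LZZ1}. The latter treat the case where $k=2$ and $\cQ_1$, $\cQ_2$ are stable. They bound the metrics induced on $\cQ_j$ by $e^{2\lambda_jt}H(t)$, and then the curvature, on compact subsets of $M\setminus\Sigma_{alg}$. Lower order terms in the growth of $H(t)$ were found by Haiden, Katzarkov, Kontsevich and Pandit \cite{HKKP} on curves; see Lam \cite{La} for semistable bundles in higher dimensions.

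We ask what the solution looks like near $\Sigma_{alg}$, and how fast the curvature grows there. Define the \emph{curvature radius} by
\[
\cR(x,t)=\sup\{R\le 1:\ |F_{H(t)}|\le R^{-2}\text{ on }B_R(x)\}.
\]
We call a function subanalytic if its graph is globally subanalytic over each member of a finite cover of $M$ by closed coordinate balls. It need not be continuous. For metrics we use holomorphic frames. The functions below are, on each ball, semialgebraic functions of $\tau$ and of finitely many holomorphic functions of $x$.

\begin{theorem}\label{main}
There are a subanalytic function $\varrho:M\times(0,1]^{k-1}\to(0,1]$, with $\varrho(x,\tau)\ge c(\tau_1\cdots\tau_{k-1})^{r\cdot r!}$, and a subanalytic family $K(x,\tau)$ of Hermitian metrics on the fibers $E_x$, with the following properties. They are constructed from the filtered bundle \eqref{HN} alone. If $H(t)$ solves \eqref{flow} and $\tau_j(t)=e^{-(\lambda_j-\lambda_{j+1})t}$, then for every $\epsilon>0$ and all $(x,t)\in M\times[0,\infty)$,
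\begin{gather}
\Xi^{-1}K(x,\tau(t))\le e^{2\lambda_kt}H(x,t)\le \Xi\, K(x,\tau(t)),\label{m1}\\
\Xi^{-1}\varrho(x,\tau(t))\le \cR(x,t)\le \Xi\,\varrho(x,\tau(t)).\label{m2}
\end{gather}
Here $\Xi=C_\epsilon(1+t)^p\varrho(x,\tau(t))^{-\epsilon}$, and $p$ does not depend on $\epsilon$. If every $\cQ_j^{**}$ is polystable, one can take $p=0$.
\end{theorem}

The function $\varrho$ is bounded below on compact sets where all $\cQ_j$ are locally free. So the case $p=0$ contains the curvature estimate of \cite{LZZ1}. The point of the theorem is that \eqref{m1} and \eqref{m2} are two-sided and hold across the singular set. They determine the rate of blow-up.

\begin{theorem}\label{rate}
The limit
\[
\kappa=\lim_{t\to\infty}\frac1t\log\Big(1+\sup_M|F_{H(t)}|\Big)
\]
exists. It depends only on the filtered bundle \eqref{HN} and the numbers $\lambda_j$, and it is a rational linear combination of the differences $\lambda_j-\lambda_{j+1}$. If some $\cQ_j$ is not locally free, then $\kappa>0$. Otherwise the curvature grows at most polynomially.
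\end{theorem}

For instance, let $k=2$ and let $\cE_1$ be a line bundle whose inclusion in $E$ has zeros, all of them transverse. Then $\kappa=\frac{2(r-1)}{r}(\lambda_1-\lambda_2)$; see Example \ref{ex1}. We do not determine the subexponential factors. In particular, we do not find the polynomial rate when $\kappa=0$.

The main argument is local, and it applies equally to singular stationary solutions. A metric on the locally free locus of a reflexive sheaf is \emph{admissible} if its curvature is locally in $L^2$ and its mean curvature is locally bounded \cite{BS}.

\begin{theorem}\label{static}
Let $\cE$ be a reflexive sheaf on $M$ with singular set $S\neq\emptyset$. There are a subanalytic function $\varrho:M\setminus S\to(0,1]$ and a subanalytic metric $K$ on $\cE|_{M\setminus S}$, constructed from $\cE$ alone, such that every admissible Hermitian-Einstein metric $H$ on $\cE$ satisfies
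\[
C_\epsilon^{-1}\varrho^{\epsilon}K\le H\le C_\epsilon\varrho^{-\epsilon}K,\qquad
C_\epsilon^{-1}\varrho^{1+\epsilon}\le\cR\le C_\epsilon\varrho^{1-\epsilon}
\]
for all $\epsilon>0$. The infimum of the numbers $\beta\ge2$ for which $\operatorname{dist}(\cdot,S)^{\beta}|F_H|$ is bounded is rational and depends only on $\cE$.
\end{theorem}

Here the balls defining $\cR$ are required to avoid $S$. The closest earlier work is that of Chen and Sun \cite{CS1,CS2}, who determined algebraically the tangent cone of such a metric at a fixed point; see also \cite{JSW}. A tangent cone can itself be singular and carry bubbles, and it does not describe the metric at the smaller scales near those loci. Y.~Li \cite{Li} constructed a local example of bubbling in dimension three, and X.~Chen \cite{Ch} studied algebraic bubbles of rank two bundles on threefolds.

Let us outline the proof. Near a point we present $E$ by generators and relations, with the generators normalized according to their expected growth. As $t\to\infty$ the presentation degenerates. The optimal extension theorem of \cite{CS1} supplies weights for which the rescaled presentations stay close to a semistable cone. We rescale until they move away from it, and then choose new weights. A Bogomolov inequality and a theorem of Maclagan show that boundedly many such steps lead to a presentation that does not degenerate. This bound makes the final scale $\varrho$ a semialgebraic function of a finite jet. The procedure is in the spirit of Langton's algorithm \cite{Lan} and of the algebraic treatment of K\"ahler-Einstein bubbles in \cite{dBS,Od,Su}.

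On the analytic side, semistability implies that the rescaled generators grow more slowly than any power of the scale. This gives the $C^0$-estimate and the upper bound for the curvature. A division lemma gives the lower bound. We use neither Uhlenbeck compactness nor the known results on the limit of the flow.

Section 2 contains the algebraic facts about semistable graded modules, and Section 3 the rescaling procedure. The $C^0$-estimate is proved in Section 4 and the local curvature estimate in Section 5. In Section 6 we deduce the theorems and compute two examples.

\section{Semistable graded modules}

In Sections 2--5 we fix the rank $r$, put $q=r!$, and assume $n\ge3$. These sections are local, so lower dimensions are covered by adding dummy variables. Let $A=\C[z_1,\dots,z_n]$, let $\cO_0$ be the ring of convergent power series, and let $\mathfrak m=(z_1,\dots,z_n)$. All gradings and filtrations are indexed by $\frac1q\Z$. We refer to \cite{HL} for the Bogomolov inequality, the Mehta-Ramanathan restriction theorem and the openness of semistability.

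Let $G$ be a finitely generated torsion-free graded $A$-module of rank $r$. For $a\in[0,1)$, let $\cG_a$ be the sheaf on $\PP^{n-1}$ defined by $\bigoplus_{i\in\Z}G_{a+i}$, so that $G_{a+i}\subset H^0(\cG_a(i))$. We call $G$ \emph{semistable} if each nonzero $\cG_a$ is semistable of slope $a$.

Fractional degrees can be removed with the map $\phi(z)=(z_1^q,\dots,z_n^q)$. The module $\phi^*G=\bigoplus_{0\le\gamma_i<q}z^\gamma G$ is $\Z$-graded by $\deg(z^\gamma g)=|\gamma|+q\deg g$. It defines the sheaf
\[
\widetilde G=\bigoplus_a(\phi^*\cG_a)(-qa).
\]
A sheaf is semistable if and only if its pull-back by $\phi$ is. Hence $G$ is semistable if and only if $\widetilde G$ is semistable of degree zero. In that case
\[
c(G)=c_2(\widetilde G)\cdot h^{n-3},
\]
where $h$ is the hyperplane class, is a nonnegative integer by the Bogomolov inequality.

Let $N$ be a finitely generated module over $A$ or $\cO_0$. A \emph{filtration at the origin} is a decreasing filtration by submodules with $N^{\ge0}=N$ and $\mathfrak mN^{\ge d}\subset N^{\ge d+1}$, where equality holds for large $d$. Its graded module is denoted by $\gr^0N$. The following is a reformulation of a result of Chen and Sun \cite{CS1,CS2}.

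\begin{lemma}\label{CS}
Every finitely generated torsion-free $\cO_0$-module $N$ of rank $r$ has a filtration at the origin for which $\gr^0N$ is semistable.
\end{lemma}

\begin{proof}
Blow up the origin, with exceptional divisor $D$. By \cite{CS1}, the sheaf $N^{**}$ has a reflexive extension $\cF$ across $D$ such that the torsion-free sheaf $\cF|_D$ has Harder-Narasimhan slopes $\mu_1>\dots>\mu_s>\mu_1-1$. Let $\cT_j$ be the quotients of this filtration, and let $\cF_j\subset\cF$ be the preimage of its $j$-th term. Give $\cF_j(-iD)$ the label $\mu_j+i\in\frac1q\Z$. These sheaves decrease as the label increases, with successive quotients $\cT_j(i)$, and their direct images filter $N^{**}$ exhaustively.

By the relative Serre theorems, multiplication by $\mathfrak m$ shifts this filtration exactly by one in large degrees. By the same theorems, its graded module, which is a submodule of $\bigoplus_{i,j} H^0(\cT_j(i))$, equals that module in large degrees. So the graded module is semistable and vanishes in negative degrees.

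By the Artin-Rees lemma, the induced filtration on $N$ is a filtration at the origin. The quotient $\gr^0N^{**}/\gr^0N=\gr^0(N^{**}/N)$ has dimension at most $n-2$. Hence $\gr^0N$ is semistable too.
\end{proof}

A \emph{filtration at infinity} of an $A$-module $N$ is an increasing exhaustive filtration by subspaces $N_{\le d}$, zero for $d\ll0$, with $z_iN_{\le d}\subset N_{\le d+1}$. Its graded module is denoted by $\gr^\infty N$. We call it \emph{split} if $N$ has a grading with $N_{\le d}=\bigoplus_{e\le d}N_e$. We call $N$ \emph{doubly filtered} if it has filtrations at the origin and at infinity whose graded modules are both semistable. The next proposition is an algebraic counterpart of the monotonicity of the Yang-Mills density.

\begin{proposition}\label{mono}
If $N$ is doubly filtered, then $c(\gr^0N)\le c(\gr^\infty N)$. If equality holds, then $N_{\le d}\cap N^{>d}=0$ for all $d$, and $\widetilde{\gr^0N}$ and $\widetilde{\gr^\infty N}$ have isomorphic double duals.
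\end{proposition}

\begin{proof}
Replacing $N$ by $\phi^*N\supset N$, we may assume that all degrees are integers. Let $Y$ be the blow-up of $\PP^n$ at the origin, $D_0$ the exceptional divisor and $D_\infty$ the hyperplane at infinity. The ruling $\pi:Y\to\PP^{n-1}$ satisfies $\pi^*h=D_\infty-D_0$. The Rees modules $\bigoplus N^{\ge d}$ and $\bigoplus N_{\le d}$ extend $N$ to a torsion-free sheaf $\cN$ on $Y$. Its restrictions to $D_0$ and $D_\infty$ are the sheaves defined by $\gr^0N$ and $\gr^\infty N$. Both have degree zero, so $c_1(\cN)=0$. Moreover
\[
c(\gr^\infty N)-c(\gr^0N)=c_2(\cN)\cdot\pi^*h^{n-2}.
\]

Let $C\subset\PP^{n-1}$ be a general complete intersection curve of high degree. Put $X=\pi^{-1}(C)$, $D=D_\infty\cap X$ and $V=(\cN|_X)^{**}$. The sheaf $\cN|_X$ is torsion-free, and it is locally free near $D$. The bundle $V|_D$ is semistable by the Mehta-Ramanathan theorem. The difference above is a positive multiple of
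\begin{equation}\label{c2}
c_2(\cN|_X)=c_2(V)+\operatorname{length}(V/\cN|_X).
\end{equation}

The curve $D$ is nef and $D^2>0$. A saturated subsheaf $\cS\subset V$ restricts to a subsheaf of $V|_D$, so $c_1(\cS)\cdot D$ is a nonpositive integer. Fix an ample class $D'$ and an integer $j$ larger than $c_1(\cS)\cdot D'$ for all such $\cS$. The terms of the Harder-Narasimhan filtration of $V$ for $jD+D'$ have nonnegative degree, so they satisfy $c_1(\cS)\cdot D=0$. By the Hodge index theorem, its quotients $\cT_i$ have $c_1(\cT_i)^2\le0$, with equality only if $c_1(\cT_i)$ is numerically trivial. The Bogomolov inequality gives
\[
2c_2(V)=-2\sum_i\operatorname{ch}_2(\cT_i)\ge-\sum_i\frac{c_1(\cT_i)^2}{\rank\cT_i}\ge0 .
\]
This proves the first assertion.

Suppose \eqref{c2} vanishes. Then $\cN|_X=V$, and $V$ is semistable with $c_1=0$ and $c_2=0$. Such a bundle is a successive extension of unitary flat bundles \cite[Theorem 2]{Si2}, so it is trivial on the fibers of $\pi$. Hence $\cN$ is locally free and trivial on the fibers over a Zariski open set $W\supset C$. Over $W$ we have $\cN=\pi^*\pi_*\cN$, so $\cN|_{D_0}\cong\cN|_{D_\infty}$ there. The complement of $W$ misses $C$, so it has codimension at least two. This gives the isomorphism of double duals. Finally, an element of $N_{\le d}\cap N^{\ge d+1}$ is a section of $\cN(dD_\infty-(d+1)D_0)$. This sheaf is $\cO(-1)^r$ on a general fiber, so the section is zero.
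\end{proof}

\begin{proposition}\label{term}
Let $N_1,N_2,\dots$ be an infinite sequence of doubly filtered modules with $\gr^0N_\alpha\cong\gr^\infty N_{\alpha+1}$. Then the filtration at infinity of some $N_\alpha$ is split.
\end{proposition}

\begin{proof}
Put $G_\alpha=\gr^\infty N_\alpha$ and $h_\alpha(d)=\sum_{e\le d}\dim (G_\alpha)_e$. The nonnegative integers $c(G_\alpha)$ do not increase. After discarding finitely many terms, we may assume that they are all equal. Proposition \ref{mono} then gives
\[
h_\alpha(d)=\dim (N_\alpha)_{\le d}\le\dim N_\alpha/N_\alpha^{>d}=h_{\alpha+1}(d).
\]
It also shows that the sheaves $\widetilde{G_\alpha}$ have the same double dual. So all $\phi^*G_\alpha$ embed in one graded free module of finite rank.

Take their initial submodules for a monomial order. By Maclagan's theorem \cite{Ma}, there is no infinite antichain of monomial ideals. Since $A$ is Noetherian, it follows from Ramsey's theorem that every sequence of monomial ideals has a nonincreasing subsequence. Applying this to each component, we find $\alpha<\beta$ such that $\dim(\phi^*G_\alpha)_i\ge\dim(\phi^*G_\beta)_i$ for all $i$. On the other hand,
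\[
\sum_{i\le j}\dim(\phi^*G_\alpha)_i=\sum_{0\le\gamma_i<q} h_\alpha\big((j-|\gamma|)/q\big).
\]
As $h_\alpha\le h_{\alpha+1}\le h_\beta$, we conclude that $h_\alpha=h_{\alpha+1}$. Thus $N=N_\alpha$ satisfies $N=N_{\le d}\oplus N^{>d}$ for all $d$, and $N_d=N_{\le d}\cap N^{\ge d}$ is the required grading.
\end{proof}

\section{Rescaling of presentations}

A \emph{presentation} is a pair $P=(w,f)$ of bounded holomorphic maps on the unit ball $B_1\subset\C^n$. Here $w$ is an $m\times l$ matrix, $f=(f_I)_{|I|=r}$ takes values in the decomposable $r$-forms on $\C^m$, and $\iota_vf=0$ for every column $v$ of $w$. We write $|P|$ for the supremum norm. Presentations arise from generators $\sigma=(\sigma_1,\dots,\sigma_m)$ of a sheaf of rank $r$ and a frame $\Omega$ of its determinant, through
\begin{equation}\label{attach}
\sigma w=0,\qquad \sigma_{i_1}\wedge\dots\wedge\sigma_{i_r}=f_I\,\Omega .
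\end{equation}
We call $P$ \emph{regular} if the germ of $\{f=0\}$ at the origin has codimension at least two and the columns of $w$ generate $\{v\in\cO_0^m:\iota_vf=0\}$. Then $\coker w$ is torsion-free of rank $r$ over $\cO_0$.

We use two operations. A \emph{change} is given by an integer $e\ge0$, a matrix $b\in GL_{m+e}(A)$, and a polynomial matrix $b'$ with $l+e$ rows. It acts by
\[
\sigma\mapsto(\sigma,0)\,b,\qquad P\cdot(b,b')=\big(b^{-1}\diag(w,1_e)\,b',\ b^*f\big),
\]
where $f$ is first pulled back by the projection $\C^{m+e}\to\C^m$.

Next, give the generators weights $d_j\ge0$ and the relations weights $d_a'$, all in $\frac1q\Z$, and put $d_I=\sum_{j\in I}d_j$. The \emph{rescaling} $S_\rho$ replaces $\sigma_j$, $w_{ja}$ and $f_I$ by
\[
\rho^{-d_j}\sigma_j(\rho z),\qquad \rho^{d_j-d_a'}w_{ja}(\rho z),\qquad \rho^{-d_I}f_I(\rho z).
\]
Taylor expansion gives $S_\rho P=\sum_{\nu}\rho^\nu P^{[\nu]}$, where $\nu\in\frac1q\Z$, each $P^{[\nu]}$ is polynomial, and only finitely many $\nu<0$ occur. We call $P$ \emph{homogeneous} if $P=P^{[0]}$. In that case $G(f)=A^m/\{v:\iota_vf=0\}$ is a graded module. A \emph{cone} is a regular homogeneous presentation such that $G(f)=\coker w$ is semistable and $d_I>0$ for all $I$.

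\begin{lemma}\label{adapt}
Let $P$ be regular with $f(0)=0$, and filter $N=\coker w$ as in Lemma \ref{CS}. After a change, there are weights such that $P^{[\nu]}=0$ for $\nu<0$ and $P^{[0]}$ is a cone with module $\gr^0N$.
\end{lemma}

\begin{proof}
Put $G=\gr^0N$. After a constant change, the first $m_0$ generators give a basis of $G_0$ and the others lie in $N^{>0}$. Give them weights $0$ and $1/q$ respectively. Append polynomial combinations of them that lift a set of homogeneous generators of positive degree, with these degrees as weights. Now the classes $\bar\sigma_j\in G_{d_j}$ generate $G$.

By Nakayama's lemma, $N^{\ge d}$ is generated by the $z^\gamma\sigma_j$ with $|\gamma|+d_j\ge d$. So every homogeneous relation among the $\bar\sigma_j$ is the initial form of a relation among the $\sigma_j$. Lift a generating set of homogeneous relations, express the lifts through the columns of $w$, and truncate the coefficients at a high order. This defines $b'$. We then have $w^{[\nu]}=0$ for $\nu<0$ and $\coker w^{[0]}=G$.

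Let $\nu_0$ be the least $\nu$ with $f^{[\nu]}\ne0$. The maps $\hat f=\zeta^{-q\nu_0}S_{\zeta^q}f$ and $\hat w=S_{\zeta^q}w$ are holomorphic in $(z,\zeta)$ near $\C^n\times\{0\}$. Suppose $G$ is locally free at $z_0$. Near $(z_0,0)$ the matrix $\hat w$ has rank $m-r$, so $\hat f$ is the product of a nowhere vanishing form and a holomorphic function $\psi$. This function is not divisible by $\zeta$. Its zero divisor does not meet $\{\zeta\neq0\}$, because $\{f=0\}$ has codimension at least two. Hence $\psi$ has no zeros. Thus $f^{[\nu_0]}$ vanishes only in codimension at least two, and it identifies $\det\widetilde G$ with $\cO(q\nu_0)$. Since $\widetilde G$ has degree zero, $\nu_0=0$. As $G$ is torsion-free of rank $r$, the presentation $P^{[0]}$ is regular.

It remains to show that $m_0<r$. The sections $\bar\sigma_1,\dots,\bar\sigma_{m_0}$ generate a subsheaf of $\widetilde G$, which has degree zero by semistability. A maximal generically independent subset of them therefore trivializes its double dual, and the remaining ones are constant combinations of this subset. So all $m_0$ sections are generically independent. If $m_0\ge r$, some $f_I^{[0]}$ would be a nonzero constant. This contradicts $f(0)=0$.
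\end{proof}

\begin{lemma}\label{open}
For every cone $P^0=(w^0,f^0)$ there are $\eta=\eta(P^0)>0$ and $C$ such that the following holds for any presentation $P=(w,f)$ with $|P-P^0|\le\eta$.
\begin{enumerate}
\item If $P$ is homogeneous, then $\{f=0\}$ has codimension at least two and $G(f)$ is semistable.
\item For every holomorphic $v:B_1\to\C^m$ there is $y\in\C^l$ with $|v(0)-w(0)y|\le C\sup_{B_1}|\iota_vf|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Away from its zeros, $\phi^*f$ defines a quotient bundle of $\bigoplus\cO(-qd_j)$ on $\PP^{n-1}$ with trivial determinant. Choose a smooth complete intersection curve that misses the zeros of $\phi^*f^0$ and on which the bundle defined by $f^0$ is semistable. Both properties persist when $f$ and the curve are slightly perturbed. The first excludes a divisor of zeros. The second, since it holds for an open set of curves, implies that $\widetilde{G(f)}$ is semistable of degree zero.

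(2) Write $Tv=\iota_vf$ and $T^0v=\iota_vf^0$. For a compact polydisc, consider the Banach space of continuous functions that are holomorphic in the interior. By Douady's theorem on privileged neighborhoods \cite[\S7]{Dou}, there is a polydisc about $0$ in $B_1$ for which, on these spaces, $T^0$ has closed range and $\ker T^0=\operatorname{im}w^0$. So for every $v$ there is $y$ with $\|v-w^0y\|\le C\|T^0v\|$ and $\|y\|\le C\|v\|$. Then $v_1=v-wy$ satisfies $Tv_1=Tv$ and
\[
\|v_1\|\le C\|Tv\|+C'\eta\|v\|.
\]
Take $C'\eta\le\frac12$, iterate, and evaluate at the origin.
\end{proof}

\begin{definition}
A \emph{type} consists of cones $P_1^0,\dots,P_L^0$, each with its weights, and a constant $C_0$; we allow $L=0$. A \emph{chain} of this type for $P=P_0$ consists of changes $(b_\alpha,b_\alpha')$ and numbers $\rho_\alpha\in(0,1]$, for $1\le\alpha\le L$. The degrees and coefficients of $b_\alpha$, $b_\alpha^{-1}$ and $b_\alpha'$ must be bounded by $C_0$. The presentations
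\[
P_\alpha'=P_{\alpha-1}\cdot(b_\alpha,b_\alpha'),\qquad P_\alpha=(w_\alpha,f_\alpha)=S_{\rho_\alpha}P_\alpha',
\]
formed with the weights of $P_\alpha^0$, must satisfy
\[
|P_\alpha^{[\nu]}|\le1\ \text{ for }\nu<0,\qquad |P_\alpha^{[0]}-P_\alpha^0|\le\tfrac12\eta(P_\alpha^0),\qquad |f_L(0)|\ge C_0^{-1}.
\]
The \emph{final scale} of the chain is $\varrho=\rho_1\cdots\rho_L$.
\end{definition}

Every $R\in[\varrho,1]$ can be written as $\rho_1\cdots\rho_{\alpha-1}\rho$ with $\rho_\alpha\le\rho\le1$. Let $P^R=(w^R,f^R)=S_\rho P_\alpha'$, and let $\sigma^R$ be the corresponding generators. At a common endpoint of two steps either choice will do, and we take $P^\varrho=P_L$. The Cauchy estimates and the Schwarz lemma give, by induction on $\alpha$,
\begin{equation}\label{neck}
|P^R|\le C,\qquad |P^R-P_\alpha^{[0]}|\le C\big(\rho^{1/q}+(\rho_\alpha/\rho)^{1/q}\big).
\end{equation}
A change multiplies $|f(0)|$ by a factor bounded above and below, and $S_\rho$ multiplies $f_I(0)$ by $\rho^{-d_I}$. All the $d_I$ lie in an interval $[1/q,\bar d]$. Therefore
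\begin{equation}\label{f0}
|f^R(0)|\le C(\varrho/R)^{1/q},\qquad C^{-1}\varrho^{\bar d}\le|f(0)|\le C\varrho^{1/q}.
\end{equation}
These constants depend only on the type and on a bound for $|P|$.

\begin{proposition}\label{finite}
Let $\mathfrak P$ be a bounded set of regular presentations of the same size, compact for locally uniform convergence. There are finitely many types such that every $P\in\mathfrak P$ with $f(0)\neq0$ has a chain of one of these types. The chain can be chosen as a semialgebraic function of a jet of $P$ at the origin, of fixed finite order.
\end{proposition}

\begin{proof}
Suppose the first assertion fails. Then there is an ultrafilter on $\{P\in\mathfrak P:f(0)\ne0\}$ such that, for each type, almost every $P$ has no chain of that type. We construct chains of a single type for almost every $P$, which is a contradiction. All limits are taken along the ultrafilter.

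Assume that $P_{\alpha-1}$ has been constructed, is bounded, has $f_{\alpha-1}(0)\ne0$, and converges to a regular presentation $\bar P_{\alpha-1}$. If $\bar f_{\alpha-1}(0)\ne0$, we stop. Otherwise apply Lemma \ref{adapt} to $\bar P_{\alpha-1}$. This gives a change, weights, and a cone $P^0=P_\alpha^0$ with module $G$. Let $\hat P$ be the result of applying the same change to $P_{\alpha-1}$.

\medskip
\emph{Choice of the scale.} Let $U$ be the group of changes $\mathbf u=(u,u')$, with $e=0$, such that
\[
\deg(u-1)_{ij}<d_j-d_i,\qquad \deg(u'-1)_{ab}<d_b'-d_a'.
\]
It is a unipotent group and a finite dimensional affine space. Put $\rho(P)=\max_{\nu<0}|P^{[\nu]}|^{1/|\nu|}$, so that $\rho(S_sP)=\rho(P)/s$. Choose $\mathbf u\in U$ to minimize
\begin{equation}\label{min}
\rho(\hat P\cdot\mathbf u)^{1/(2q)}+|\mathbf u-1|.
\end{equation}
Set $P_\alpha'=\hat P\cdot\mathbf u$ and $\rho_\alpha=\rho(P_\alpha')$. We have $\rho_\alpha>0$, since $f_{\alpha-1}(0)\ne0$ and all $d_I>0$. Since $\rho(\hat P)\to0$, we also have $\mathbf u\to1$ and $\rho_\alpha\to0$. Thus $P_\alpha=S_{\rho_\alpha}P_\alpha'$ is bounded and satisfies the conditions for this step of a chain. It converges to a polynomial presentation
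\[
\bar P_\alpha=(\bar w,\bar f)=P^0+\sum_{\nu<0}\bar P_\alpha^{[\nu]}.
\]

\emph{The limit is regular.} Let $N_\alpha$ be the cokernel of $\bar w$ over $A$, with generators $\sigma_j$. Let $(N_\alpha)_{\le d}$ be the span of the $z^\gamma\sigma_j$ with $|\gamma|+d_j\le d$. Then $\gr^\infty N_\alpha$ is a quotient of $G$. Its rank is at least $r$, because $\bar f\neq0$ annihilates the columns of $\bar w$. As $G$ is torsion-free of rank $r$, we get $\gr^\infty N_\alpha=G$. In particular $N_\alpha$ is torsion-free of rank $r$. The polynomials $\bar f_I$ have no common factor, since its leading form would divide every $f_I^0$. Hence $\bar P_\alpha$ is regular.

\medskip
\emph{The filtration at infinity is not split.} Suppose it is. The component of $\sigma_j$ of degree $d_j$ differs from $\sigma_j$ by an element of $(N_\alpha)_{<d_j}$. So a change in $U$ makes the generators homogeneous, and their module of relations is then $\operatorname{im}w^0$. The lower order terms of the new relation matrix lie in this module, so a second change in $U$ turns that matrix into $w^0$. The new $r$-form has the same kernel as $f^0$, no common factor, and leading part $f^0$. It therefore equals $f^0$. Thus $\bar P_\alpha\cdot\mathbf v=P^0$ for some $\mathbf v\in U$.

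Define $\tilde{\mathbf v}\in U$ by $\tilde v_{ij}(z)=\rho_\alpha^{d_j-d_i}v_{ij}(z/\rho_\alpha)$, and likewise for the second matrix. Then
\[
S_{\rho_\alpha}(P_\alpha'\cdot\tilde{\mathbf v})=P_\alpha\cdot\mathbf v\to P^0,\qquad |\tilde{\mathbf v}-1|\le C\rho_\alpha^{1/q}.
\]
So $\rho(P_\alpha'\cdot\tilde{\mathbf v})=o(\rho_\alpha)$, and the value of \eqref{min} at $\mathbf u\tilde{\mathbf v}$ is at most $|\mathbf u-1|+o(\rho_\alpha^{1/(2q)})$. This contradicts the choice of $\mathbf u$.

\medskip
If the construction did not stop, the next step would give each $N_\alpha$ a filtration at the origin with $\gr^0N_\alpha=\gr^\infty N_{\alpha+1}$. This is excluded by Proposition \ref{term}. So the construction stops, and the first assertion follows.

A jet of $P$ and the data of a chain determine the jets of the same order of all $P_\alpha$. If the order is large, the conditions defining a chain of one of our types are therefore semialgebraic in the jet and these data. The last assertion follows by semialgebraic choice.
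\end{proof}

\section{$C^0$-estimate for the rescaled generators}

In this section and the next we consider the following data, defined near $\overline{B_1}$:
\begin{itemize}
\item a K\"ahler form $\omega\ge C_1^{-1}\omega_{\mathrm{Euc}}$ with $\|\omega\|_{C^2}\le C_1$;
\item a reflexive sheaf $\cE$ of rank $r$ with an admissible metric $H$ such that $|\Lambda_\omega F_H|\le C_1$;
\item generators $\sigma$ of $\cE$, a frame $\Omega$ of $\det\cE$, and a presentation $P$ satisfying \eqref{attach} and $|P|\le C_1$.
\end{itemize}
At scale $R$ we pull back $\cE$, $H$ and $\Omega$ by $z\mapsto Rz$, and we use $R^{-2}$ times the pull-back of $\omega$. Bando and Siu \cite[Theorem 2]{BS} proved that local sections of a reflexive sheaf have locally bounded norm for an admissible metric. So
\[
\|\sigma\|=\max_j\sup_{B_1}|\sigma_j|_H
\]
is finite. With $\Delta=2\sqrt{-1}\Lambda_\omega\partial\bar\partial$, the inequality $\Delta|\sigma_j|^2\ge-C|\sigma_j|^2$ holds across the singular set. We also use the standard inequality \cite{Si1}
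\begin{equation}\label{logtr}
\Delta\log\big(1+\tr(K^{-1}H)\big)\ge-2|\Lambda_\omega F_H|-2|\Lambda_\omega F_K|
\end{equation}
for two metrics on the same holomorphic bundle.

\begin{lemma}\label{step}
Let $g$ be the $r$-form of a homogeneous presentation. Assume that $\{g=0\}$ has codimension at least two and that $G=G(g)$ is semistable. Let $\omega_0$ be a constant K\"ahler form and $0<\epsilon<1$. There are $\theta\in(0,\frac14)$ and $\eta>0$ such that
\[
|f-g|+\|\omega-\omega_0\|_{C^2}+\sup|\Lambda_\omega F_H|\le\eta\quad\Longrightarrow\quad\|S_\theta\sigma\|\le\theta^{-\epsilon}\|\sigma\|.
\]
\end{lemma}

\begin{proof}
In this proof $|z|$ is the length for $\omega_0$. Let $Z=\{g=0\}\cup\{0\}$, and let $\pi:\C^n\setminus Z\to\PP^{n-1}$ be the projection. On $\C^n\setminus Z$ the module $G$ defines the bundle $\bigoplus_a\pi^*\cG_a$, with generators $\bar\sigma_j$.

A semistable reflexive sheaf has admissible metrics whose mean curvature is uniformly as close to the Einstein constant as we wish \cite{LZZ2}. Take such metrics $K_a$ on $\cG_a^{**}$, for the Fubini-Study form $\sqrt{-1}\partial\bar\partial\log|z|^2$, and put
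\[
K=\bigoplus_a|z|^{2a}\pi^*K_a .
\]
Since $\cG_a$ has slope $a$, the factor $|z|^{2a}$ cancels the Einstein constant. We can therefore arrange that
\[
2|\Lambda_{\omega_0}F_K|\le\epsilon\,\Delta_{\omega_0}\log|z|.
\]
The Bando-Siu bound for $\cG_a^{**}$ and for its dual gives, on $B_1\setminus Z$,
\begin{equation}\label{Kb}
|\bar\sigma_j|_K\le C|z|^{d_j},\qquad |\iota_vg|\le C|\bar\sigma v|_K\quad(v\in\C^m).
\end{equation}
In this proof $C$ depends on $K$, $g$ and $\omega_0$, but not on $\theta$.

Fix $\theta<\frac14$, and consider a sequence of data, indexed by $i$, with $\eta\to0$ and $\|\sigma^i\|=1$. On a compact subset of $B_1\setminus Z$ where $g_I\ne0$, the tuple $\sigma^i_I$ is a frame for large $i$. Let $H_I^i$ and $K_I$ be the Gram matrices of $\sigma_I^i$ and $\bar\sigma_I$, and put
\[
u_I^i=\log\big(1+\tr(K_I^{-1}H_I^i)\big).
\]
By \eqref{Kb} and \eqref{logtr},
\[
0\le u_I^i\le C\big(1+\big|\log|g_I|\big|\big),\qquad \Delta_{\omega_i}(u_I^i+\epsilon\log|z|)\ge-o(1)
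\]
locally uniformly. So the $u_I^i$ are locally bounded in $W^{1,2}$, and a subsequence converges almost everywhere.

By Cramer's rule, the transition matrix from $\sigma_I^i$ to $\sigma_J^i$ converges to the one from $\bar\sigma_I$ to $\bar\sigma_J$. Hence $u_I^i-u_J^i\to0$, and the limits define a single function $u$ on $B_1\setminus Z$. The function $u+\epsilon\log|z|$ is subharmonic there. By the \L ojasiewicz inequality it grows at most logarithmically near $Z$. There are cut-off functions vanishing near $Z$, with derivatives supported at distance comparable to $s$ from $Z$, whose Laplacians have $L^1$-norm $O(s^2)$. It follows that $u+\epsilon\log|z|$ is subharmonic on $B_1$. The mean value inequality then gives $e^u\le C|z|^{-\epsilon}$ on $B_{1/2}$.

Using Cramer's rule and \eqref{Kb} again, we obtain
\[
\limsup_i|\sigma_j^i|^2\le e^u|\bar\sigma_j|_K^2\le C|z|^{2d_j-\epsilon}\quad\text{almost everywhere on }B_{1/2}.
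\]
Since $|\sigma^i_j|\le1$, we can integrate this over $B_{2\theta}$ by Fatou's lemma. The mean value inequality for $|\sigma_j^i|^2$ gives
\[
\limsup_i\|S_\theta\sigma^i\|\le C\theta^{-\epsilon/2}
\]
along the subsequence. If $\theta$ is chosen with $C<\theta^{-\epsilon/2}$, there is thus no sequence of counterexamples.
\end{proof}

\begin{proposition}\label{C0}
Suppose that $P$ has a chain with final scale $\varrho$. Then for every $\epsilon>0$,
\[
\|\sigma^R\|\le C_\epsilon R^{-\epsilon}\|\sigma\|\qquad(\varrho\le R\le1),
\]
where $C_\epsilon$ depends only on $\epsilon$, $C_1$ and the type.
\end{proposition}

\begin{proof}
Each change costs a bounded factor, so it suffices to treat one step $\alpha$. Consider the pairs $(g,\omega_0)$ in which $g$ comes from a homogeneous presentation within $\frac12\eta(P_\alpha^0)$ of $P_\alpha^0$, and $\omega_0$ is a constant form satisfying our bounds. They form a compact set. By Lemma \ref{open}(1), Lemma \ref{step} applies to each of them. Take a finite cover by the resulting neighborhoods, with numbers $\theta_1,\dots,\theta_s$.

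At scale $R$ the K\"ahler form is within $CR$ of a constant form, and the mean curvature is at most $C_1R^2$. By \eqref{neck}, every limit of presentations $P^R$ with $\rho\to0$ and $\rho_\alpha/\rho\to0$ is one of the homogeneous presentations just considered. So there is a positive $\theta_0\le\min_i\theta_i$ with the following property. Whenever $\rho_\alpha/\theta_0\le\rho\le\theta_0$, we have
\[
\|\sigma^{\theta_iR}\|\le\theta_i^{-\epsilon}\|\sigma^R\|\quad\text{for some }i.
\]
We iterate this inequality. The remaining ranges of scales have bounded ratio, and there we use the trivial bound $\|S_\theta\sigma\|\le\theta^{-\max d_j}\|\sigma\|$.
\end{proof}

\section{Local curvature estimate}

We first record the interior estimate with explicit dependence on the $C^0$-bound. The test function is of the kind used in \cite[Section 4]{LZZ1}.

\begin{lemma}\label{int}
Let $H(t)$ solve the equation in \eqref{flow} on the trivial bundle over $B_1\times[-1,0]$. Assume $|\lambda|+|\Lambda_\omega F_H|\le C_1$ and $\Theta^{-1}\le H\le\Theta$. Then, on $B_{1/2}\times\{0\}$,
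\[
|H^{-1}\partial H|_H\le C\Theta,\qquad |F_H|\le C\Theta^2 .
\]
\end{lemma}

\begin{proof}
Multiplying $H$ by $e^{-2\lambda t}$, we may assume $\lambda=0$. Put $T=H^{-1}\partial H$. Since the reference metric is flat, the formulas in \cite[Sections 3 and 4]{LZZ1} give
\[
(\Delta-\partial_t)|T|_H^2\ge2|\nabla T|_H^2-C|T|_H^2,\qquad (\Delta-\partial_t)\tr H\ge c\,\Theta^{-1}|T|_H^2 .
\]
If $\chi$ is a space-time cut-off function and $C'$ is large, then $\chi^2|T|_H^2+C'\Theta\tr H$ is a subsolution of the heat equation. The maximum principle gives $|T|_H\le C\Theta$ in the interior.

Now dilate parabolically about a given point by the factor $C\Theta$, and make $H$ the identity at that point by a constant change of frame. The bounds on $T$ and $H^{-1}\partial_tH$ show that $H$, $H^{-1}$ and $dH$ are bounded on the unit cylinder. The equation has the form $(\Delta-\partial_t)H=\bar\partial H*H^{-1}*\partial H$. So the $L^p$ and Schauder estimates bound the rescaled curvature.
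\end{proof}

We return to the data of Section 4. Let $\cR$ be the supremum of all $R\le1$ such that $\cE$ is locally free on $B_R$ and $|F_H|\le R^{-2}$ there. Given a chain, let $K$ be the quotient metric on the fiber at the origin induced by the generators $\sigma^\varrho(0)$.

\begin{theorem}\label{local}
Suppose that $P$ has a chain with final scale $\varrho$, and that $C_1^{-1}\le|\Omega|_H\le C_1$. Put $\Theta=\varrho^{-\epsilon}\max(1,\|\sigma\|)$. Then, at the origin,
\[
C^{-1}\Theta^{-p}K\le H\le C\Theta^pK,\qquad \cR\le C\Theta^p\varrho .
\]
Suppose in addition that $H$ is the value at $t=0$ of a solution of the flow on $[-1,0]$ with $|\lambda|+|\Lambda_\omega F|\le C_1$. Then also $\cR\ge C^{-1}\Theta^{-p}\varrho$. Here $p$ depends only on $r$, and $C$ only on $\epsilon$, $C_1$ and the type.
\end{theorem}

\begin{proof}
Proposition \ref{C0} gives $\|\sigma^R\|\le C\Theta$ for all $R\in[\varrho,1]$. In particular $H\le C\Theta^2K$ at the origin. Since $|\Omega|_K$ is comparable to $|f_L(0)|^{-1}$, the determinant of $K^{-1}H$ is bounded below. This proves the metric estimate.

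For some $I$ we have $|(f_L)_I|\ge c$ on a ball $B_c$. There $\sigma^\varrho_I$ is a holomorphic frame. Its Gram matrix is at most $C\Theta^2$ and has determinant at least $c$. The same holds for all $t\in[-1,0]$, because $H^{-1}\partial_tH$ is bounded. Lemma \ref{int}, applied at scale $c\varrho$, gives the lower bound for $\cR$.

For the upper bound we may assume $\cR\ge C_2\varrho$, where $C_2$ is large. By \eqref{neck}, we have $|P^R-P_\alpha^0|\le\eta(P_\alpha^0)$ for all $R$ outside at most $2L$ intervals of bounded logarithmic length. Choose such an $R$ in $[\cR/C_2,\cR/2]$.

On $B_\cR$ the metric $He^{-C|z|^2/\cR^2}$ is Nakano positive. By the Ohsawa-Takegoshi theorem and the mean value inequality, an orthonormal basis at the origin extends to holomorphic sections $\xi_1,\dots,\xi_r$ with $|\xi_i|_H\le C$ on $B_{\cR/2}$. Work at scale $R$, and write $\xi_i=\sigma^Rv_i$ with $v_i$ holomorphic on $B_1$. For $|J|=r-1$ we have
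\[
(\iota_{v_i}f^R)_J\,\Omega=\xi_i\wedge\sigma^R_{j_1}\wedge\dots\wedge\sigma^R_{j_{r-1}},
\]
so $|\iota_{v_i}f^R|\le C\Theta^{r-1}$. By Lemma \ref{open}(2), we can write $\xi_i(0)=\sigma^R(0)v_i'$ with $|v_i'|\le C\Theta^{r-1}$. Using \eqref{f0}, we conclude that
\[
1=|\xi_1\wedge\dots\wedge\xi_r|(0)\le C\Theta^{r(r-1)}|f^R(0)|\le C\Theta^{r(r-1)}(\varrho/\cR)^{1/q}.\qedhere
\]
\end{proof}

\section{Proof of the theorems}

To apply Theorem \ref{local} to the flow, we need a bound at the unit scale that holds across the singular set. As in \cite{HKKP}, we compare the flow with an approximate solution. Put $\vartheta=0$ if all $\cQ_j^{**}$ are polystable, and $\vartheta=1$ otherwise.

\begin{lemma}\label{top}
Let $H(t)$ solve \eqref{flow}. Then $\log\det(H_0^{-1}H(t))$ is uniformly bounded. Every local holomorphic section $s$ of $\cE_j$ satisfies, on compact subsets of its domain,
\[
|s|_{H(t)}\le C(1+t)^{C\vartheta}e^{-\lambda_jt}.
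\]
\end{lemma}

\begin{proof}
The function $\log\det(H_0^{-1}H(t))$ solves the linear heat equation with a fixed source term of mean zero. This gives the first assertion.

Use the filtration \eqref{HN} if $\vartheta=0$, and a Harder-Narasimhan-Seshadri filtration if $\vartheta=1$. Let $\cT_i$ be its quotients, and put $\nu_i=\lambda_j$ when $\cT_i$ is a subquotient of $\cQ_j$. Let $\Sigma$ be the set where some $\cT_i$ is not locally free. Let $\delta\le1$ be a regularized distance to $\Sigma$, with $\delta=1$ if $\Sigma$ is empty. By \cite{BS}, each $\cT_i^{**}$ has an admissible Hermitian-Einstein metric $K_i$. Off $\Sigma$, split $E=\bigoplus\cT_i$ smoothly using $H_0$, and let $\gamma$ be the strictly upper triangular part of $\bar\partial_E$.

Local sections of $\cT_i^{**}$ and of its dual are bounded for $K_i$. By the \L ojasiewicz inequality, each point of $M\setminus\Sigma$ is therefore the center of a ball of radius $c\delta^{p_0}$ with the following property. The ball carries a holomorphic frame adapted to the filtration in which $H_0^{\pm1}$ and $K_i^{\pm1}$ are at most $C\delta^{-p_0}$. Lemma \ref{int} then bounds the first derivatives of $K_i$ by a power of $\delta^{-1}$. So there is $p_1$ such that
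\[
|\gamma|^2+|\nabla\gamma|\le C\delta^{-p_1}\quad\text{with respect to }\textstyle\bigoplus K_i .
\]

Define
\[
K(t)=\bigoplus_ie^{-2a_i(t)}K_i,\qquad a_i(t)=\nu_it-\vartheta\, i\,(2p_1+2)\log(1+t).
\]
For $i<i'$ we have $e^{a_{i'}-a_i}\le C(1+t)^{-2p_1-2}$. Put $u=\log(1+\tr(K^{-1}H))$. The Gauss-Codazzi equations and the parabolic form of \eqref{logtr} give
\[
(\partial_t-\Delta)u\le\big|K^{-1}\partial_tK+2(\sqrt{-1}\Lambda_\omega F_K-\lambda)\big|_K\le\frac{C\delta^{-p_1}}{(1+t)^{2p_1+2}}+\frac{C\vartheta}{1+t}.
\]
Since $\Lambda_\omega F_{H(t)}$ is bounded, we also have $0\le u\le C(1+t+|\log\delta|)$.

Let $\chi_t=\chi((1+t)^2\delta)$, where $\chi$ is a cut-off function equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. The set $\{\chi_t\ne1\}$ has volume at most $C(1+t)^{-8}$, and $|\Delta\chi_t|+|\partial_t\chi_t|\le C(1+t)^4$. Hence
\[
\frac{d}{dt}\int_M\chi_tu\le\frac{C}{(1+t)^2}+\frac{C\vartheta}{1+t},\qquad\int_M(1-\chi_t)u\le C .
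\]
It follows that $\int_Mu\le C+C\vartheta\log(1+t)$.

Finally, the function $v=\max(\log|s|_{H(t)}+\lambda_jt,0)$ satisfies
\[
v\le u+C(1+|\log\delta|)+C\vartheta\log(1+t).
\]
It also satisfies $\Delta v\ge-C$, including along $\Sigma$, because $s$ is a holomorphic section of $E$. The mean value inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Cover $M$ by finitely many small coordinate balls $B_1\subset B_3$. On $B_3$, choose a frame $\Omega_0$ of $\det E$. For each $j$, choose a tuple $s_j$ of sections of $\cE_j$ that generates $\cQ_j$, and a relation matrix $w_{jj}$ with $\coker w_{jj}=\cQ_j$. These relations lift to relations $\sum_{i\le j}s_iw_{ij}=0$ in $E$. For $\tau\in(0,1]^{k-1}$ put
\[
\sigma_j=(\tau_j\cdots\tau_{k-1})^{-1}s_j,\qquad w_{ij}(\tau)=\tau_i\cdots\tau_{j-1}w_{ij},\qquad\Omega=\prod_{j<k}\tau_j^{-\rank\cE_j}\,\Omega_0 .
\]
Then $\sigma w(\tau)=0$. The functions in \eqref{attach} are
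\[
f_I(z,\tau)=\prod_{j<k}\tau_j^{\rank\cE_j-n_j(I)}f_I(z,1,\dots,1),
\]
where $n_j(I)$ is the number of indices of $I$ in the first $j$ blocks. If one of the exponents is negative, then $f_I=0$. So $(w,f)$ is polynomial in $\tau$ and extends to $\tau\in[0,1]^{k-1}$.

At a point where all $\cQ_j$ are locally free, some $f_I$ with all exponents zero is nonzero. Hence $\{f(\cdot,\tau)=0\}$ has codimension at least two for every $\tau$, and $\coker w(\tau)$ has rank at least $r$. This cokernel has a filtration whose graded pieces are quotients of the $\cQ_j$. Comparing ranks shows that they equal the $\cQ_j$. So the cokernel is torsion-free of rank $r$.

It follows that the presentations $P_{x,\tau}(z)=(w,f)(x+z,\tau)$, for $|x|\le1$ and $\tau\in[0,1]^{k-1}$, form a compact set of regular presentations. Since the $s_j$ generate $E$, we have $|f(x,\tau)|\ge c(\tau_1\cdots\tau_{k-1})^r$. Proposition \ref{finite} gives a chain for each $P_{x,\tau}$ with $\tau\in(0,1]^{k-1}$. Let $\varrho(x,\tau)$ be its final scale, and let $K(x,\tau)$ be the metric of Theorem \ref{local}. They are semialgebraic functions of $\tau$ and of finitely many holomorphic functions of $x$. The lower bound for $\varrho$ follows from \eqref{f0}. On $M$ we use, at each point, the first ball that contains it. Neither $\omega$ nor $H_0$ has entered the construction.

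Now take $\tau=\tau(t)$ and the metric $\hat H=e^{2\lambda_kt}H(t)$. We have
\[
|\sigma_j|_{\hat H}=e^{\lambda_jt}|s_j|_{H(t)},\qquad |\Omega|_{\hat H}=|\Omega_0|_{H(t)},
\]
the second because $\sum_j\lambda_j\rank\cQ_j=0$. By Lemma \ref{top}, $\|\sigma\|\le C(1+t)^{C\vartheta}$ and $|\Omega|^{\pm1}\le C$. The curvature radii defined by coordinate balls and by geodesic balls are comparable. Theorem \ref{local}, with $\epsilon$ suitably decreased, therefore gives \eqref{m1} for $t\ge0$ and \eqref{m2} for $t\ge1$. For $t\le1$, both $\cR$ and $\varrho$ are bounded above and below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
The function $\varrho_{\min}(\tau)=\inf_x\varrho(x,\tau)$ is positive and subanalytic. By \cite[Corollary 2.15]{DMM}, such a function is given piecewise by finite compositions of field operations, roots and restricted analytic functions.

Let $\Gamma$ be the $\mathbb Q$-span of the numbers $\lambda_j-\lambda_{j+1}$. Consider the germs at $t=\infty$ of the form
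\[
e^{-bt}\psi(e^{-b_1t},\dots,e^{-b_st}),
\]
where $b,b_i\in\Gamma$, $b_i>0$, and $\psi$ is a convergent real power series with $\psi(0)\neq0$. Together with $0$, these germs are closed under the operations above, and each has a constant sign for large $t$. Hence
\[
\varrho_{\min}(\tau(t))=(c+o(1))e^{-bt}\quad\text{for some }c>0,\ b\in\Gamma .
\]
By the definition of $\cR$, we have $(\inf_x\cR(x,t))^{-2}=\max(1,\sup_M|F_{H(t)}|)$. Letting $\epsilon\to0$ in \eqref{m2}, we find that $\kappa$ exists and equals $2b$.

If some $\cQ_j$ is not locally free at $x$, then $f(x,0)=0$, because $\coker w|_{\tau=0}=\bigoplus\cQ_j$. So $|f(x,\tau)|\le C\max_j\tau_j$, and \eqref{f0} gives $b>0$. If all $\cQ_j$ are locally free, then $|f|\ge c$ and therefore $\varrho\ge c$. In that case \eqref{m2} is a polynomial bound for the curvature.
\end{proof}

\begin{proof}[Proof of Theorem \ref{static}]
On each of finitely many coordinate balls, choose generators and relations for $\cE$ and a frame $\Omega$ of $\det\cE$. The translates of the resulting presentation form a compact set of regular presentations, and $\{f=0\}=S$. Define $\varrho$ and $K$ by Proposition \ref{finite} as before. The Bando-Siu bound gives $\|\sigma\|+|\Omega|^{\pm1}\le C$. Since $H$ is a stationary solution of the flow, Theorem \ref{local} gives both estimates.

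Let $\delta$ be a subanalytic function comparable to the distance from $S$. By \eqref{f0}, the subanalytic function $s\mapsto\inf_{\delta\ge s}\varrho$ is positive. It is therefore comparable to $s^b$ as $s\to0$, for some $b\in\mathbb Q$. For $\beta\ge2$, the bound $|F_H|\le C\delta^{-\beta}$ is equivalent to $\cR\ge c\,\delta^{\beta/2}$. So the infimum in the theorem is $\max(2,2b)$.
\end{proof}

Theorem \ref{local} applies to any chain, so rates can be computed by exhibiting one. In both examples below, $k=2$ and $\cE_1$ is a line bundle with local generator $s$. We write $\tau=\tau_1$.

\begin{example}\label{ex1}
Suppose that $s$ has zeros and vanishes transversally. Near a zero we can write $s=z_1e_1+\dots+z_re_r$ in suitable coordinates and a suitable frame. Take the generators $\tau^{-1}s,e_1,\dots,e_r$. Then $w=(-\tau,z_1,\dots,z_r)^T$, and $f$ has the same entries up to sign.

Give the first generator weight $0$, the others weight $1/(r-1)$, and the relation weight $r/(r-1)$. For $\tau=0$ this is a cone: its module is the direct sum of $A$ and a module whose sheaf restricts to a twist of the tangent bundle on a general $\PP^{r-1}$. At a center $x$ near the zero set, a single step gives a chain with
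\[
\varrho\asymp|x_1|+\dots+|x_r|+\tau^{(r-1)/r}.
\]
Hence $\kappa=\frac{2(r-1)}{r}(\lambda_1-\lambda_2)$. For $n\ge2$, an example with $r=n$ is the cokernel of
\[
(X_0^3,X_1,\dots,X_n):\cO(-1)\to\cO(2)\oplus\cO^n
\]
on $\PP^n$, with $\cE_1=\cO(2)$.
\end{example}

\begin{example}
Let $n=r=2$ and $s=(z_1^2+z_2^j)e_1-z_1z_2e_2$, where $j\ge3$. Such bundles exist on $\PP^2$ by the Serre construction. At the origin take the generators
\[
\sigma_0=\tau^{-1}s,\quad \sigma_1=e_1,\quad \sigma_2=e_2,\quad \sigma_3=z_2e_2-z_1e_1,
\]
with weights $0,2,2,j+1$. The relations are
\[
z_2\sigma_2-z_1\sigma_1=\sigma_3,\qquad z_2^j\sigma_1-z_1\sigma_3=\tau\sigma_0,
\]
with weights $3$ and $j+2$. The cone is $A\oplus(z_1z_2,z_1^2,z_2^{j+1})$, and $\rho_1\asymp\tau^{1/(j+2)}$.

At this scale the second relation eliminates $\sigma_0$, and the first becomes $z_2\sigma_2-z_1\sigma_1=\rho_1^{j-2}\sigma_3$. This is the situation of Example \ref{ex1}, so $\rho_2\asymp\rho_1^{(j-2)/2}$. Thus
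\[
\lim_{t\to\infty}\frac1t\log\cR(0,t)^{-2}=\frac{j}{j+2}(\lambda_1-\lambda_2).
\]
In particular, the rate is not determined by the leading term of $s$.
\end{example}

\end{document}
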